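\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Tr}{\mathbf{T}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Dat}{\mathbf{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathtt{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\underline{\textit{#1}}\par\nopagebreak\smallskip}

\title{Boltzmann Equation with Infinite Entropy: Global Existence,\\ Weak Stability, and Weak-Strong Uniqueness}
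\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct global solutions of the spatially inhomogeneous 3-d hard sphere Boltzmann equation for large initial data of infinite entropy. The initial datum is any non-negative measure with finite mass and second moments for which the conditional entropy of the position, given the velocity, is finite. No smallness or symmetry is required, and the velocity distribution may contain Dirac masses. This class is propagated by the equation. It contains the DiPerna--Lions class, all spatially homogeneous measures of finite energy, and those singular data of Qi's recent local theory that have finite mass and second moments. The main point is a bound on the entropy that singular particles bring into the rest of the gas when they collide. It follows from compensated integrability and the geometry of collision spheres. We also prove weak stability, including the zero-temperature limit, and weak-strong uniqueness.
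\end{abstract}

\tableofcontents

\section{Introduction}

The large-data theory of the Boltzmann equation
\[
\partial_tf+v\cdot\nabla_xf=\Q(f,f)
\]
rests on the $H$-theorem. DiPerna and Lions \cite{DL89,DL91} constructed global renormalized solutions for all data with finite mass, second moments and \textit{entropy}. In their proof the entropy prevents concentration, and its dissipation controls the gain term by the loss term. Recent preprints \cite{OAI} show that uniqueness fails in this generality.

When the entropy is infinite, solutions are known in three settings. In the spatially homogeneous theory, finite mass and energy suffice \cite{MW,Abr}, even for measures \cite{LM}. In the perturbative theory, one can treat small perturbations of equilibrium in weighted $L^1_vL^\infty_x$ \cite{GMM}. In the local-in-time theory, Qi \cite{Qi} recently proved well-posedness, weak stability and the kinetic limit of the hard sphere gas for large data in a Gaussian-weighted, uniformly local version of $L^1_vL^\infty_x$. To our knowledge, there is no global existence theorem for general large inhomogeneous data of infinite entropy. Even in one space dimension, the recent global result of Zhu \cite{Zhu} assumes bounded data of finite relative entropy.

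Such data describe gases at zero temperature. A cold beam is a Dirac mass in velocity, as in Grad's picture of an infinitely strong shock \cite{Grad,CFG}, and the model example of \cite{Qi} is the collision of two nearly cold clouds. The local theory cannot simply be continued by the DiPerna--Lions theorem: at every time some particles have not yet collided, so a Dirac mass never disappears.

In this paper we prove global existence with \textit{no assumption on the entropy of the velocity distribution}. If $\mu=\int f\,dx$ is the velocity marginal of a density $f$, then
\[
\int f\log f\,dxdv=\int f\log\frac f\mu\,dxdv+\int\mu\log\mu\,dv .
\]
We show that only the first term needs to be finite. Unlike the sum, this term is not monotone in time, and our main estimate says that it grows at most logarithmically.

We now fix the setting. The position $x$ belongs to $X=\Tor^3=\R^3/\mathbb Z^3$ or to $X=\R^3$. For $v,v_*\in\R^3$ and $\sigma\in\mathbb S^2$, put
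\[
z=v-v_*,\qquad v'=\frac{v+v_*}2+\frac{|z|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|z|}2\sigma .
\]
We write $d\sigma$ for the uniform probability measure on $\mathbb S^2$. Thus $v'$ is uniformly distributed on the collision sphere $\mathtt S_{v,v_*}$ with diameter $[v,v_*]$. For non-negative measures $m,m_*$ on $\R^3$ with finite mass and first moment, the gain operator and the collision frequency are
\begin{equation}\label{eq:Q}
\int\varphi\,d\Q^+(m,m_*):=\int\pi|z|\,\varphi(v')\,d\sigma\,dm(v)\,dm_*(v_*),\qquad
\nu[m](v):=\int\pi|v-v_*|\,dm(v_*).
\end{equation}
The operator $\Q^+$ is symmetric. With $\Tr:=\partial_t+v\cdot\nabla_x$, the hard sphere Boltzmann equation is
\begin{equation}\label{eq:B}
\Tr f+\nu[f]f=\Q^+(f,f).
\end{equation}
The involution $(v,v_*,\sigma)\mapsto(v',v_*',z/|z|)$ preserves $dv\,dv_*d\sigma$ and $|z|$. For a function $g(v)$ we therefore have $\Q^+(g,g)=\int\pi|z|g'g_*'\,d\sigma dv_*$, in the usual notation. The entropy dissipation is
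\begin{equation}\label{eq:D}
D(g):=\frac14\int\pi|z|\,(gg_*-g'g_*')\log\frac{gg_*}{g'g_*'}\,d\sigma\,dv\,dv_* .
\end{equation}
Let $\jb v=(1+|v|^2)^{1/2}$. We use the weight
\[
W(t,x,v):=\jb v^2\quad\text{if }X=\Tor^3,\qquad W(t,x,v):=\jb v^2+|x-tv|^2\quad\text{if }X=\R^3 .
\]
It is a collision invariant and $\Tr W=0$. On the torus we set $\jb x:=1$. The total variation norm is $\|\cdot\|$, and weak convergence of measures is tested against bounded continuous functions.

\subsection{Statement of Global Existence Result, and Examples of Singular Initial Data}

\begin{definition}\label{def:class}
\textbf{\textup{[Conditional entropy]}} Let $f$ be a finite non-negative measure on $X\times\R^3$ with velocity marginal $\mu$. Define
\[
\HH(f):=\int p\log^+p\,dx\,d\mu(v)\quad\text{if }f=p(x,v)\,dx\,d\mu(v),
\]
and $\HH(f):=+\infty$ if there is no such density $p$. For $N>0$, let $\Dat_N$ be the set of those $f$ for which
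\[
\int W(0)\,df+\HH(f)\le N .
\]
\end{definition}

Any finite measure $\lambda$ on $\R^3$ can be used to check that $\HH$ is finite:
\begin{equation}\label{eq:anylambda}
f=F\,dx\,d\lambda\quad\Longrightarrow\quad\HH(f)\le\int F\log^+F\,dx\,d\lambda+\|\lambda\| .
\end{equation}
Indeed, $\mu=\theta\lambda$ with $\theta=\int F\,dx$, so $p=F/\theta$, and $\theta\log^+(1/\theta)\le1$.

Our solutions are the mild solutions of \cite{DL89}, with Lebesgue measure in $v$ replaced by a general reference measure. Write $U^\sharp(t,x,v):=U(t,x+tv,v)$. For a family $u(t,x,dv)$ of measures, $u(t)$ denotes the measure $u(t,x,dv)\,dx$.

\begin{definition}\label{def:mild}
\textbf{\textup{[Mild solution]}} Let $\lambda$ be a $\sigma$-finite measure on $\R^3$, let $U,R,\nu\ge0$ be Borel functions of $(t,x,v)$, and put $u=U\lambda$, $r=R\lambda$. We say that $\Tr u+\nu u=r$ holds along characteristics if, for $dx\,d\lambda$-almost every $(x,v)$, the functions $\nu^\sharp,R^\sharp$ are locally integrable in $t\ge0$, and $U^\sharp$ is a locally absolutely continuous solution of $\partial_tU^\sharp+\nu^\sharp U^\sharp=R^\sharp$.

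A mild solution of \eqref{eq:B} is a family $f=F\lambda\ge0$, with mass and energy locally bounded in time, such that $\Q^+(f,f)\ll\lambda$ for almost every $(t,x)$ and \eqref{eq:B} holds along characteristics.
\end{definition}

Replacing $\lambda$ by a larger measure does not affect the definition. If $\lambda=dv$, the chain rule along characteristics shows that a mild solution is a renormalized solution. Indeed, $\nu[f]f/(1+f)$ is locally integrable, and integrating the equation for $\log(1+f)$ shows that $\Q^+(f,f)/(1+f)$ is too.

For an initial datum $f^0$, let $\lambda_0$ be its velocity marginal and put $\lambda_1:=\Q^+(\lambda_0,\lambda_0)$. We sort the particles into three generations. The part $h_0$ has never collided. The part $h_1$ comes directly from a collision between two particles of $h_0$. The part $g$ is everything else. With $f=h_0+h_1+g$ and $\nu=\nu[f]$, this means
\begin{equation}\label{eq:split}
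\left\{\begin{aligned}
\Tr h_0+\nu h_0&=0,\\
\Tr h_1+\nu h_1&=\Q^+(h_0,h_0),\\
\Tr g+\nu g&=\Q^+(h_1+g,\,f+h_0).
\end{aligned}\right.
\end{equation}
The three equations add up to \eqref{eq:B}.

\begin{definition}\label{def:adm}
\textbf{\textup{[Admissible solution]}} A global mild solution $f$ with initial datum $f^0$ is $\Lambda$-admissible if the following hold.
\begin{itemize}
\item[(a)] We have $f=h_0+h_1+g$, where $h_i=p_i(t,x,v)\lambda_i(dv)$ and $p_0,p_1,g$ are non-negative functions. The system \eqref{eq:split} holds along characteristics, with $h_0(0)=f^0$ and $h_1(0)=g(0)=0$.
\item[(b)] The total mass and momentum are constant. The quantities $\int|v|^2df(t)$ and $\int W(t)\,df(t)$ do not exceed their initial values.
\item[(c)] For every $T\ge0$,
\begin{equation}\label{eq:ent}
\int g\log^+g\,(T)\,dxdv+\int_0^T\!\!\int_XD(g)\,dxdt\le\Lambda\log(e+T).
\end{equation}
\end{itemize}
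\end{definition}

\begin{theorem}\label{th:main}
\textbf{\textup{[Global Existence]}} Let $X=\Tor^3$ or $X=\R^3$. For every $N>0$ there are constants $\Lambda$ and $C$ such that every $f^0\in\Dat_N$ is the initial datum of a global $\Lambda$-admissible solution $f$ of \eqref{eq:B}, which satisfies
\begin{equation}\label{eq:prop}
\HH(f(t))\le C\log(e+t)\qquad\text{for all }t\ge0 .
\end{equation}
If $f^0$ is a function, then $f\in C([0,\infty);L^1(X\times\R^3))$ and $f$ is a renormalized solution.
\end{theorem}

We give four examples. In each we assume $\int W(0)\,df^0<\infty$.

\medskip\noindent\textit{Finite entropy.} If $f^0\log^+f^0\in L^1$, apply \eqref{eq:anylambda} with $\lambda=e^{-|v|^2}dv$. These are the data of \cite{DL89}.

\medskip\noindent\textit{Homogeneous gases.} On the torus, $\HH(dx\otimes\mu)=0$ for every finite measure $\mu$.

\medskip\noindent\textit{Cold clouds.} Let $f^0=\sum_k\rho_k(x)\,dx\otimes\mu_k$ be a finite sum, where $\rho_k\log^+\rho_k\in L^1$ and the $\mu_k$ are arbitrary probability measures, for instance Dirac masses. Taking $\lambda=\sum_k\mu_k$ bounds $\HH(f^0)$ independently of the $\mu_k$. Likewise, any measure whatsoever has finite $\HH$ after it is mollified in $x$ alone.

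\medskip\noindent\textit{The space $\mathbf L^1_{\gamma,\delta}$ of \cite{Qi}.} Its elements satisfy $\sup_{x_0}\int\sup_{|x-x_0|\le\delta}f^0(x,v)\,dv<\infty$. Cover $X$ by balls of radius $\delta$ centered at the points $x_k$ of a lattice, and take $\lambda=\sum_k\jb{x_k}^{-4}\sup_{|x-x_k|\le\delta}f^0(x,v)\,dv$. Then $F\le C\jb x^4$ in \eqref{eq:anylambda}, so $\HH(f^0)<\infty$.

\subsection{Statement of Stability and Uniqueness Results}

Let $\tau_y$ denote translation by $y$ in the variable $x$.

\begin{theorem}\label{th:stab}
\textbf{\textup{[Weak Stability]}} Let $f_n$ be $\Lambda$-admissible solutions with data $f_n^0\in\Dat_N$. Suppose that $f_n^0\to f^0\in\Dat_N$ weakly, that $\int W(0)\,df_n^0\to\int W(0)\,df^0$, and that
\begin{equation}\label{eq:equi}
\lim_{y\to0}\sup_n\|\tau_yf_n^0-f_n^0\|=0 .
\end{equation}
Then, along a subsequence, $f_n(t)\to f(t)$ weakly and locally uniformly in $t\ge0$, where $f$ is a $\Lambda$-admissible solution with datum $f^0$. Moreover, $\int\varphi(v)f_n(t,x,dv)$ converges in $L^1([0,T]\times X)$ for every $T$ and every continuous $\varphi$ of at most linear growth.

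\textbf{\textup{[Weak-Strong Uniqueness]}} Let $f$ be an admissible solution. Let $\bar f$ be a mild solution on $[0,T]$ with the same datum, and suppose that $\int\jb v^3\bar f(t,x,dv)\in L^1([0,T];L^\infty(X))$. Then $f=\bar f$ on $[0,T]$.
\end{theorem}

In particular, the two-cloud example of \cite{Qi} has a zero-temperature limit for all times, along a subsequence, and the limit solves \eqref{eq:B}. On the torus, every admissible solution with datum in $\mathbf L^1_{\gamma,\delta}$ is a global continuation of the local solution of \cite{Qi}.

\begin{remark}\textup{Condition \eqref{eq:equi} cannot be dropped. On the torus, the interleaved beams
\[
2\cdot\one_{\sin(2\pi nx_2)>0}\,\delta_{(1,0,0)}(dv)+2\cdot\one_{\sin(2\pi nx_2)<0}\,\delta_{(-1,0,0)}(dv)
\]
are stationary admissible solutions. Their weak limit $\delta_{(1,0,0)}+\delta_{(-1,0,0)}$ is not a stationary solution.}
\end{remark}

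\begin{remark}\textup{We do not treat $L^1$ data with $\HH(f^0)=\infty$, or data of infinite mass. We also make no claim on the derivation of these weak solutions from the hard sphere gas. The long-time derivation in \cite{DHM} requires a solution with a pointwise Gaussian bound.}
\end{remark}

\subsection{Idea of the Proof of Main Results}

Removing finitely many generations in order to gain regularity is a classical device in the homogeneous theory \cite{Abr,MW}. It is carried over to inhomogeneous singular data in \cite{Qi}, through the fact that the integral of $\Q^+$ over any plane is bounded by the masses of its arguments. We use this fact to control the collisions within $h=h_0+h_1$. It also provides velocity averaging for the singular measure $h_1$.

The difficulty at large times lies in the collisions between $h$ and $g$. Suppose that a particle of $h$ with velocity $v_*$ hits a particle of $g$ with velocity $v$. Then $g$ loses one particle and gains two, and $\int(g\log g-g)$ changes on average by
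\begin{equation}\label{eq:J}
J(v,v_*):=2\int\log g(v')\,d\sigma-\log g(v).
\end{equation}
The total number of these collisions is bounded, because each of them uses up a particle of $h$. But $J$ is unbounded, and no pointwise bound is available for the density of $g$ or of $h$.

As a toy example, let $g$ be a Maxwellian with density $\rho$ and temperature $\theta$. Then $J=\log g(v_*)$, and uniformly in $v_*$,
\[
\int|v-v_*|\,g(v)\,e^{J/9}\,dv\le\CC\rho\theta^{1/2}\big(\rho\theta^{-3/2}\big)^{1/9}=\CC\rho^{2/3}\big(\rho^{4/3}\theta\big)^{1/3}\le\CC\big(\rho+\rho^{4/3}\theta\big).
\]
The quantity $\rho^{4/3}\theta$ is exactly what Serre's compensated integrability \cite{Serre} bounds in $L^1_{t,x}$, using only the conservation laws. Hence $J$ has an exponential moment with respect to $dt\,dx$, for every fixed $v_*$. The dual of exponential integrability is $L\log L$ in $x$ for fixed velocity, and this is the conditional entropy.

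Proposition \ref{prop:key} extends the toy inequality to arbitrary $g$, at the price of adding the entropy dissipation to the right side. The dissipation then enters the entropy balance under a logarithm, and can be absorbed.

Section \ref{sec:gen} treats the generations $h_0,h_1$ and the approximate equation. Section \ref{sec:key} proves the exponential estimate, and Section \ref{sec:ent} deduces \eqref{eq:ent}. In Section \ref{sec:limit} we pass to the limit. Velocity averaging is not available for $h_0$, and we replace it by an $L^1$ contraction property of the loss term.

\paragraph{Constants.} The symbol $\CC$ denotes absolute constants, and $C$ denotes constants depending only on $N$, unless stated otherwise. We repeatedly use
\begin{equation}\label{eq:young}
s\log^+y\le s\log^+(s/\kappa)+\kappa y\qquad(s,y\ge0,\ \kappa>0),
\end{equation}
which follows from $\log^+(\kappa y/s)\le\kappa y/s$.

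\section{Singular Generations and Truncated Equation}\label{sec:gen}

\subsection{Reference Measures}

For a non-negative measure $r$ on $\R^3$, define
\[
[r]:=\sup\Big\{|I|^{-1}\,r(\{v:v\cdot e\in I\})\ :\ e\in\mathbb S^2,\ I\subset\R\text{ a bounded open interval}\Big\}.
\]
Put $\lambda_{ij}:=\Q^+(\lambda_i,\lambda_j)$ for $i,j\in\{0,1\}$, so that $\lambda_{00}=\lambda_1$.

\begin{lemma}\label{lem:ref}
Suppose that $\int\jb v^2d\lambda_0\le N$. Then $\int\jb v\,d\lambda_1+[\lambda_1]\le C$, and $\lambda_{10},\lambda_{11}$ are functions of $L^2(\R^3)$ norm at most $C$. Moreover, $\Q^+(r,m)\ll dv$ for every $m$ whenever $r\ll\lambda_1+dv$.
\end{lemma}

\begin{proof}
The moment bound follows from $|z|\jb{v'}\le(\jb v+\jb{v_*})^2$, and the bound on $[\lambda_1]$ from Lemma \ref{lem:plane}. The mass of $\lambda_{1j}$ is then at most $C$. By Lemma \ref{lem:carleman}, $\lambda_{1j}\le C|\cdot|^{-1}*\lambda_j$, and the right side is bounded in $L^2+L^\infty$. Together with the mass bound, this gives the $L^2$ bound. Finally, $r$ is an increasing limit of measures with finite $[\,\cdot\,]$, to which Lemma \ref{lem:carleman} applies.
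\end{proof}

\subsection{Estimates of the Singular Generations}

We treat the true equation together with a DiPerna--Lions type truncation. For $n\in\{1,2,\dots\}\cup\{\infty\}$, define
\[
B:=a\,b(z),\qquad b(z):=\pi\min(|z|,n),\qquad a(t,x):=\Big(1+\frac1n\int f(t,x,dv)\Big)^{-1}.
\]
Let $\Q_B^+$, $\nu_B$ and $D_B$ be given by \eqref{eq:Q} and \eqref{eq:D} with $\pi|z|$ replaced by $B$.

A \textit{split solution of order $n$} with data $(h^0,g^0)$ is a non-negative triple $h_0=p_0\lambda_0$, $h_1=p_1\lambda_1$, $g$ which solves \eqref{eq:split} along characteristics, with $\Q_B^+$ in place of $\Q^+$ and $\nu=\nu_B[f]$, and which starts from $(h^0,0,g^0)$. Here $\lambda_0$ is the velocity marginal of $h^0$. The measures $\lambda_1,\lambda_{ij}$ are always built with the untruncated operator. Since $B\le\pi|z|$, we can write
\[
\Q_B^+(h_i,h_j)=s_{ij}(t,x,v)\,\lambda_{ij}(dv).
\]

\begin{lemma}\label{lem:h}
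Consider a split solution of any order with $h^0\in\Dat_N$ and $\|f(t)\|\le N$ for all $t$. For $i,j\in\{0,1\}$ and $T\ge0$,
\begin{align}
&\int_0^\infty\!\!\int W\nu\,dh_i(t)\,dt\le N,\label{eq:h1}\\
&\int p_i\log^+p_i\,(T)\,dx\,d\lambda_i+\int_0^T\!\!\int\nu\,p_i\log^+p_i\,dx\,d\lambda_i\,dt\le C\log(e+T),\label{eq:h2}\\
&\int_0^T\!\!\int s_{ij}\log^+s_{ij}\,dx\,d\lambda_{ij}\,dt\le C\log(e+T).\label{eq:h3}
\end{align}
\end{lemma}

\begin{proof}
Along a characteristic, $W$ is constant, $p_0$ decreases, and $\int_0^\infty(\nu p_0)^\sharp dt\le p_0(0)$. This gives \eqref{eq:h1} and \eqref{eq:h2} for $i=0$. Similarly, $\int_0^\infty(\nu p_1)^\sharp dt\le\int_0^\infty s_{00}^\sharp dt$. As $W$ is a collision invariant,
\[
\int Ws_{00}\,d\lambda_1=\int W\nu_B[h_0]\,dh_0\le\int W\nu\,dh_0,
\]
and \eqref{eq:h1} follows for $i=1$.

The measure $\lambda_{ij}$ is the image of $\pi|z|\,d\sigma\,d\lambda_i(v)\,d\lambda_j(v_*)$ under the map $v'$. Hence $s_{ij}$ is the conditional expectation of $\frac B{\pi|z|}p_i(v)p_j(v_*)$ given $v'$. Jensen's inequality gives, at almost every $(t,x)$,
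\begin{equation}\label{eq:jensen}
\begin{split}
\int s_{ij}\log^+s_{ij}\,d\lambda_{ij}&\le\int B\,\big(\log^+p_i(v)+\log^+p_j(v_*)\big)\,dh_i(v)\,dh_j(v_*)\\
&\le\int\nu\log^+p_i\,dh_i+\int\nu\log^+p_j\,dh_j .
\end{split}
\end{equation}
This proves \eqref{eq:h3} for $i=j=0$.

Let $\beta(p):=\int_0^p\log^+q\,dq\ge p\log^+p-p$. By the chain rule and \eqref{eq:young},
\[
\Tr\beta(p_1)+\nu p_1\log^+p_1=s_{00}\log^+p_1\le s_{00}\log^+s_{00}+s_{00}\log(1+T)+\frac{p_1}{1+T}.
\]
Integration gives \eqref{eq:h2} for $i=1$. The remaining cases of \eqref{eq:h3} now follow from \eqref{eq:jensen}.
\end{proof}

\subsection{Solutions of the Truncated Equation}

\begin{lemma}\label{lem:approx}
Let $n<\infty$, let $h^0\ge0$ be a bounded function with $W(0)h^0\in L^1$, and let $g^0=n^{-1}e^{-W(0)}$. There is a global split solution of order $n$ with these data, whose components are functions. For $0\le t\le T$,
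\[
\|f(t)\|_{L^\infty}+\int W\big(\Q_B^+(f,f)+\nu f\big)(t)\,dxdv\le C',\qquad|\log g|\le C'W,
\]
where $C'$ depends on $n$, $T$ and $h^0$. The function $f$ satisfies the local conservation laws of mass and momentum. Its total mass, momentum and energy, as well as $\int Wf\,dxdv$, are constant.
\end{lemma}

\begin{proof}
We have $0\le\nu\le\pi n^2$. Write the system for $u=(h_0,h_1,g)$ as $\Tr u+\pi n^2u=\Phi(u)$. The map $\Phi$ preserves non-negativity, and the factor $a$ makes it globally Lipschitz on the non-negative cone of $(L^1)^3$.

It has at most linear growth in $L^1(W\,dxdv)$, because $\int W\Q_B^+(f,f)\,dv=\int W\nu f\,dv$. It also has at most linear growth in $L^\infty$. To see this, use the symmetry $\sigma\mapsto-\sigma$ to restrict to $\sigma\cdot(v_*-v)\ge0$. On this set the map $v_*\mapsto v'$ is injective with Jacobian at least $1/8$. Therefore
\[
\Q_B^+(f,f)\le16\pi n\,a\,\|f\|_{L^\infty}\int f\,dv\le16\pi n^2\|f\|_{L^\infty}.
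\]
Picard iteration now gives a global non-negative solution with the stated upper bounds. Duhamel's formula shows that $h_i\ll\lambda_i$ and $g\ge n^{-1}e^{-\pi n^2t}e^{-W}$. The conservation laws hold because the collision terms are integrable against $W$ and $a$ does not depend on the velocities.
\end{proof}

\section{Entropy Input of a Collision}\label{sec:key}

In this section $(t,x)$ is frozen. We consider a function $g(v)>0$ with $\jb v^2g\in L^1$ and $\jb v^{-2}\log g\in L^\infty$. The estimates do not depend on the size of the latter norm. Define the $4\times4$ matrix and the weak dissipation
\[
\A[g]:=\int\binom1v\otimes\binom1v\,g\,dv,\qquad
D_1(g):=\int\min(|z|,1)\Big(\sqrt{gg_*}-\sqrt{g'g_*'}\Big)^2d\sigma\,dv\,dv_* .
\]
Set
\[
\rho:=\int g\,dv,\qquad G(g):=\int\jb v^2g\,dv+\big(\det\A[g]\big)^{1/3}+D_1(g),\qquad\Gamma:=\frac{G(g)}\rho\ge1 .
\]

\subsection{Mass Away from a Plane}

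If $\rho$ is large and $\Gamma$ is not, almost all of the mass lies near a plane.

\begin{lemma}\label{lem:halo}
There is a plane $\mathtt{PL}\subset\R^3$ such that, with $d(v):=\operatorname{dist}(v,\mathtt{PL})$,
\[
\int\min(d,1)^5\,g\,dv\le\CC\,\Gamma^2\rho^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $u$ be the mean velocity of $g$, and let $\Pi=\int(v-u)\otimes(v-u)g\,dv$. Let $e$ be a unit eigenvector for the smallest eigenvalue $\varpi$ of $\Pi$, and take $\mathtt{PL}=u+e^\perp$. Since $\det\A[g]=\rho\det\Pi\ge\rho\varpi^3$, we have $\int d(v)^2g\,dv=\varpi\le\Gamma\rho^{2/3}$. Hence
\begin{equation}\label{eq:cheb}
M(w):=\int_{d(v)\ge w}g\,dv\le\Gamma\rho^{2/3}w^{-2}.
\end{equation}
The exponent $2/3$ is too large, and we improve it by using the dissipation. For $0<w\le1$, let $E$ be the set of $(v,v_*,\sigma)$ such that
\[
d(v)\ge w,\qquad d(v_*)<w/2,\qquad d(v')\ge w/16,\qquad d(v_*')\ge w/16 .
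\]
The first two conditions imply $|z|\ge w/2$. Given these two, Lemma \ref{lem:plane} shows that each of the last two fails for a set of $\sigma$ of measure at most $1/4$. Using $gg_*\le2g'g_*'+2(\sqrt{gg_*}-\sqrt{g'g_*'})^2$ and the collision involution, we get
\[
\frac12M(w)\big(\rho-M(w/2)\big)\le\int_Egg_*\le2M(w/16)^2+\frac4wD_1(g).
\]
By \eqref{eq:cheb} and $D_1(g)\le\Gamma\rho$, it follows that
\[
\rho M(w)\le5M(w/16)^2+\frac8wD_1(g)\le\CC\,\Gamma^2w^{-4}\big(\rho^{4/3}+\rho\big).
\]
For $\rho\ge1$ this gives $M(w)\le\CC\Gamma^2w^{-4}\rho^{1/2}$. For $\rho\le1$ the same bound follows from $M(w)\le\rho$. The integral to be estimated equals $\int_0^15w^4M(w)\,dw$.
\end{proof}

\subsection{Exponential Moment of the Entropy Input}

\begin{proposition}\label{prop:key}
Let $J$ be defined by \eqref{eq:J}. For every $v_*\in\R^3$,
\[
\int|v-v_*|\,g(v)\,e^{J(v,v_*)/14}\,dv\le\CC\,\jb{v_*}\,G(g).
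\]
\end{proposition}

\begin{proof}
Let $\phi:=\min(d,1)^5g$, with $d$ as in Lemma \ref{lem:halo}. Define
\[
U(v):=\exp\int\log\phi(v')\,d\sigma,\qquad V(v):=\frac{|z|^2U(v)}{\|\phi\|_{L^1}} .
\]
Lemma \ref{lem:geo} gives $\int V^3dv\le\CC$. The logarithmic estimate of Lemma \ref{lem:plane} gives
\[
\exp\int\log g(v')\,d\sigma\le\CC\max(1,|z|^{-5})\,U(v).
\]
By Lemma \ref{lem:halo}, $\|\phi\|_{L^1}^2\le\CC\Gamma^4\rho$. Consequently
\begin{equation}\label{eq:eJ}
e^J\le\CC\max(1,|z|^{-10})\frac{U^2}g\le\CC\max(1,|z|^{-14})\,\Gamma^4\,\frac{\rho V^2}g .
\end{equation}
Introduce
\[
\Theta(v):=\Gamma+\jb v^2+\frac{\rho V^3}g+\frac{\rho\jb v^{-4}}g\ge1,\qquad\text{for which}\qquad\int g\,\Theta\,dv\le\CC\,G(g).
\]
We have
\[
\Gamma^4\,\frac{\rho V^2}g=\Gamma^4\Big(\frac{\rho V^3}g\Big)^{2/3}\Big(\frac{\rho\jb v^{-4}}g\Big)^{1/3}\jb v^{4/3}\le\Theta^{17/3},
\qquad\max(|z|,1)\le2\jb{v_*}\Theta^{1/2}.
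\]
Since $\frac12+\frac{17}{42}<1$, inequality \eqref{eq:eJ} yields $|z|e^{J/14}\le\CC\jb{v_*}\Theta$. Integrate against $g$.
\end{proof}

\section{Uniform Entropy Bound}\label{sec:ent}

We use the following theorem of Serre \cite{Serre}, who also applied it to the Boltzmann equation in the manner of Lemma \ref{lem:serre}. If $\A$ is a smooth, compactly supported field of positive semi-definite symmetric $4\times4$ matrices on $\R^4$, with row-wise divergence $\operatorname{Div}\A$, then
\begin{equation}\label{eq:serre}
\int_{\R^4}(\det\A)^{1/3}\le\CC\,\|\operatorname{Div}\A\|^{4/3}.
\end{equation}
By mollification and Fatou's lemma, this extends to compactly supported $L^1$ fields whose divergence is a finite measure.

\begin{lemma}\label{lem:serre}
Let $f$ be given by Lemma \ref{lem:approx}, with $\int Wf\,dxdv\le N$. Then
\[
\int_0^T\!\!\int_X\big(\det\A[g]\big)^{1/3}dxdt\le C(1+T).
\]
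\end{lemma}

\begin{proof}
The local conservation laws say that $\operatorname{Div}_{t,x}\A[f]=0$. Apply \eqref{eq:serre} to $\one_{[k,k+1]}(t)\chi(x)\A[f]$. On the torus, extend $f$ periodically and take a fixed cutoff $\chi$ equal to $1$ on the unit cube. On $\R^3$, take cutoffs $\chi\uparrow1$ with uniformly bounded gradients. In both cases the divergence has total variation at most $\CC N$. Sum over the integers $0\le k\le T$, and note that $0\le\A[g]\le\A[f]$ implies $\det\A[g]\le\det\A[f]$.
\end{proof}

\begin{proposition}\label{prop:ent}
Let $f$ be given by Lemma \ref{lem:approx}, with $h^0\in\Dat_N$ and $\int Wf\,dxdv\le N$. For every $T\ge0$,
\[
\int g\log^+g\,(T)\,dxdv+\int_0^T\!\!\int_XD_B(g)\,dxdt\le C\log(e+T),
\]
where $C$ depends only on $N$.
\end{proposition}

\begin{proof}
\step{Step 1: Entropy balance.}
With $h=h_0+h_1$, the third equation of \eqref{eq:split} reads
\[
\Tr g=\big(\Q_B^+(g,g)-\nu_B[g]g\big)+\big(2\Q_B^+(g,h)-\nu_B[h]g\big)+\big(2s_{10}\lambda_{10}+s_{11}\lambda_{11}\big).
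\]
Multiply by $\log g$ and integrate. By Lemma \ref{lem:approx}, all terms are absolutely integrable, and $Y:=\int_0^T\int D_B(g)\,dxdt$ is finite. We have $g^0\le1$ and $g\log^+(1/g)\le Wg+e^{-W}$. Therefore
\begin{equation}\label{eq:balance}
\int g\log^+g\,(T)\,dxdv+Y\le C+I_0+I_1+2K_0+K_1,
\end{equation}
where
\[
I_i:=\int_0^T\!\!\int B\,g(v)\,p_i(v_*)\,J(v,v_*)\,dv\,d\lambda_i(v_*)\,dxdt,\qquad
K_j:=\int_0^T\!\!\int s_{1j}\log^+g\,d\lambda_{1j}\,dxdt .
\]

\step{Step 2: Collisions within the singular generations.}
Apply \eqref{eq:young} with $y=g^{1/2}$ and $\kappa=(1+T)^{-1}\jb x^{-2}$:
\[
\tfrac12s_{1j}\log^+g\le s_{1j}\log^+s_{1j}+s_{1j}\log(1/\kappa)+\kappa g^{1/2}.
\]
The first term is controlled by \eqref{eq:h3}. For the second, note that $\int s_{1j}\,d\lambda_{1j}\le\int\nu\,dh_1$ and that $\log(1/\kappa)\le\CC W\log(e+T)$ for $t\le T$. It is therefore controlled by \eqref{eq:h1}. By the Cauchy--Schwarz inequality and Lemma \ref{lem:ref}, the third term contributes at most $\|\jb x^{-2}\|_{L^2(X)}\|\lambda_{1j}\|_{L^2}N^{1/2}\le C$. Hence $K_j\le C\log(e+T)$.

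\step{Step 3: Collisions between singular and regular particles.}
The inequality $(\alpha-\beta)\log(\alpha/\beta)\ge4(\sqrt\alpha-\sqrt\beta)^2$ gives $aD_1(g)\le D_B(g)$. By Proposition \ref{prop:key} and Lemmas \ref{lem:ref} and \ref{lem:serre},
\[
\int_0^T\!\!\int B\,g\,e^{J/14}\,dv\,d\lambda_i(v_*)\,dxdt\le C\int_0^T\!\!\int a\,G(g)\,dxdt\le C(1+T+Y).
\]
Now apply \eqref{eq:young} with $s=p_i(v_*)$, $y=e^{J/14}$ and $\kappa=(1+T+Y)^{-1}$. Since $\int Bg(v)\,dv\le\nu(v_*)$, we obtain
\[
\frac{I_i}{14}\le\int_0^T\!\!\int\nu\,p_i\big(\log^+p_i+\log(1+T+Y)\big)\,d\lambda_i\,dxdt+C\le C\log(e+T+Y),
\]
by \eqref{eq:h1} and \eqref{eq:h2}. Thus the right side of \eqref{eq:balance} is at most $C\log(e+T+Y)$. After enlarging $C$, this is at most $C\log(e+T)+Y/2$, and the proposition follows.
\end{proof}

\section{Global Existence, Weak Stability, and Weak-Strong Uniqueness}\label{sec:limit}

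\subsection{Compactness of Split Solutions}

\begin{proposition}\label{prop:compact}
For each $n$, let $f_n=h_{0,n}+h_{1,n}+g_n$ be a split solution of order $n$ or $\infty$, with kernel $B_n=a_nb_n$ and data $(h_n^0,g_n^0)$. Assume that:
\begin{itemize}
\item[(i)] the $h_n^0$ belong to $\Dat_N$, satisfy \eqref{eq:equi}, and converge weakly to $f^0$, while $g_n^0\to0$ in $L^1$;
\item[(ii)] the mass of $f_n(t)$ is constant in time, and $\int W(t)\,df_n(t)\le N$;
\item[(iii)] $g_n$ satisfies \eqref{eq:ent}, with $D_{B_n}$ in place of $D$.
\end{itemize}
Then, along a subsequence, the three components converge weakly, locally uniformly in time, to a split solution of order $\infty$ with data $(f^0,0)$ which satisfies \eqref{eq:ent}. Their velocity averages against continuous functions of at most linear growth converge in $L^1([0,T]\times X)$ for every $T$. The map $t\mapsto f^\sharp(t)$ is continuous in total variation.
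\end{proposition}

\begin{proof}
By a diagonal argument it suffices to work on $\Omega=[0,T]\times X$. In this proof, constants may depend on $N$, $\Lambda$ and $T$. We write
\[
\mm_n(t,x):=\int\jb v\,f_n(t,x,dv),\qquad\nu_n:=\nu_{B_n}[f_n]\le\CC\jb v\mm_n,\qquad h_n:=h_{0,n}+h_{1,n},\qquad r_n:=h_{1,n}+g_n .
\]
The letter $u_n$ stands for any one of the three components. The reference measures $\lambda_{i,n}$ converge weakly to the measures $\lambda_i$ associated with $f^0$, because the second moments of $\lambda_{0,n}$ are bounded.

\step{Step 1: Truncation and uniform integrability.}
For $K\ge2$, define
\[
\bar h_{i,n}:=\min(p_{i,n},K)\one_{|v|\le K}\,\lambda_{i,n},\qquad\bar g_n:=\min(g_n,K)\one_{|v|\le K}.
\]
By \eqref{eq:h2}, (ii) and (iii), the mass of $(u_n-\bar u_n)(t)$ is at most $C/\log K$. The energy bound and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:trunc}
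\sup_n\sup_{t\le T}\int\jb v\,d(u_n-\bar u_n)(t)\le\eps(K):=C(\log K)^{-1/2}.
\end{equation}
Also $\int\jb v\,\bar u_n(t,x,dv)\le C_K$. Hence the functions $\mm_n$ are uniformly integrable on $\Omega$. They are tight, because $\jb x\jb v\le CW$. Since $1-a_n\le\min(1,\mm_n/n)$, it follows that
\begin{equation}\label{eq:an}
\int_\Omega(1-a_n)\,\mm_n\,dxdt\to0 .
\end{equation}
Splitting according to whether $p_{i,n}\le K$ and using \eqref{eq:h2}, we get for every Borel set $E\subset\Omega$
\begin{equation}\label{eq:UI}
\int_E\Big(\int\nu_n\,h_n(t,x,dv)\Big)dxdt\le CK\int_E\mm_n\,dxdt+\frac C{\log K}.
\end{equation}
So the functions $\int\nu_n\,dh_n$ are uniformly integrable on $\Omega$ as well.

\step{Step 2: Continuity in time.}
For $t_1<t_2$, Duhamel's formula gives $u_n^\sharp(t_2)\ge\bar u_n^\sharp(t_1)\exp(-\int_{t_1}^{t_2}\nu_n^\sharp\,dt)$. Since $\int_X\nu_n\,dx\le C\jb v$,
\[
\big\|\big(u_n^\sharp(t_1)-u_n^\sharp(t_2)\big)_+\big\|\le\eps(K)+C_K(t_2-t_1).
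\]
By conservation of mass, the sum of these three quantities equals the corresponding sum for the negative parts. Thus there is a non-decreasing function $\omega$, independent of $n$, with $\omega(0+)=0$ and
\begin{equation}\label{eq:time}
\|u_n^\sharp(t_2)-u_n^\sharp(t_1)\|\le\omega(t_2-t_1).
\end{equation}
By (ii) and the Arzel\`a--Ascoli theorem, we may assume that $u_n(t)\to u(t)$ weakly, uniformly in $t\le T$. The limits $h_0,h_1,g$ satisfy \eqref{eq:time}. We put $r=h_1+g$ and $f=h_0+r$.

Any weak limit point of $\bar h_{i,n}(t)$ is at most $K\,dx\,d\lambda_i$. Therefore \eqref{eq:trunc} gives $h_i(t)\ll dx\,d\lambda_i$, and likewise $g(t)\in L^1$. By \eqref{eq:time}, the densities can be chosen jointly measurable.

\step{Step 3: Velocity averages of $h_{1,n}$ and $g_n$.}
We adapt the averaging argument of \cite{GLPS}. For these two components, $\bar u_n=q_n\ell_n$, where $0\le q_n\le K$ and $\ell_n$ is the restriction of $\lambda_{1,n}$ or of $dv$ to $\{|v|\le K\}$. By Lemma \ref{lem:ref}, $\|\ell_n\|+[\ell_n]\le C_K$. Extend $q_n$ by zero for $t\notin[0,T]$. For $\varphi\in C_c(\R^3)$ and $\delta>0$, put
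\[
w_n(t,x):=\frac1\delta\int_0^\delta\!\!\int\varphi(v)\,q_n(t-s,x-sv,v)\,d\ell_n(v)\,ds .
\]
By \eqref{eq:trunc} and \eqref{eq:time},
\begin{equation}\label{eq:avg}
\Big\|w_n-\int\varphi\,du_n\Big\|_{L^1(\Omega)}\le C\|\varphi\|_\infty\big(\eps(K)+\omega(\delta)+\delta\big).
\end{equation}
In the Fourier variables $(\xi_0,\xi)$ dual to $(t,x)$, the average in $s$ is a multiplier of modulus at most $\zeta:=\min(1,2\delta^{-1}|\xi_0+\xi\cdot v|^{-1})$. The bound on $[\ell_n]$ gives $\int\zeta^2d\ell_n\le C_{K,\delta}/|\xi|$. When $|\xi_0|\ge2K|\xi|$, we also have $\int\zeta^2d\ell_n\le C_{K,\delta}/\xi_0^2$. Altogether,
\[
\int\zeta^2d\ell_n\le C_{K,\delta}\,(1+|\xi_0|+|\xi|)^{-1}.
\]
Since $\int q_n^2\,d\ell_n\,dxdt\le KNT$, the Cauchy--Schwarz inequality shows that $w_n$ is bounded in $H^{1/2}(\R\times X)$. By \eqref{eq:avg} and tightness, $\int\varphi\,du_n$ is relatively compact in $L^1(\Omega)$. Step 2 identifies the limit:
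\begin{equation}\label{eq:strong}
\int\varphi(v)\,u_n(t,x,dv)\to\int\varphi(v)\,u(t,x,dv)\qquad\text{in }L^1(\Omega).
\end{equation}
The energy bound extends this to continuous $\varphi$ of at most linear growth. Take $\varphi=|v-\cdot|$. Using \eqref{eq:an}, the bound $0\le\pi|z|-b_n(z)\le\pi|z|^2/n$, and Lipschitz continuity in $v$, we obtain
\begin{equation}\label{eq:nur}
\sup_{|v|\le R}\big\|\nu_{B_n}[r_n](v)-\nu[r](v)\big\|_{L^1(\Omega)}\to0\qquad\text{for every }R .
\end{equation}

\step{Step 4: Velocity averages of $h_{0,n}$.}
We omit the index $n$, write $p=p_0$, and denote translation by $y$ with a tilde. Let $m=\min(p,\tilde p)$, $k=p-m$ and $\tilde k=\tilde p-m$. Along characteristics,
\begin{equation}\label{eq:kato}
\Tr|p-\tilde p|\le-\nu k-\tilde\nu\tilde k+|\nu-\tilde\nu|\,m .
\end{equation}
Put $Lq:=b*(q\lambda_0)$. Then $|\nu-\tilde\nu|\le aLk+\tilde aL\tilde k+\eta$, where
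\[
\eta:=|a-\tilde a|\,Lm+\big|\nu_B[r]-\tau_y(\nu_B[r])\big|\le\nu+\tilde\nu .
\]
Since $b$ is even, $\int a(Lk)m\,d\lambda_0=\int a(Lm)k\,d\lambda_0\le\int\nu k\,d\lambda_0$, and the same holds with tildes. These terms, which are integrable by \eqref{eq:h1}, are therefore absorbed by the negative terms of \eqref{eq:kato}. On $\{m>K\}$ we have $\eta m\le\nu p\one_{p>K}+\tilde\nu\tilde p\one_{\tilde p>K}$. Restoring the index and using \eqref{eq:h2}, we find
\[
\sup_{t\le T}\|\tau_yh_{0,n}(t)-h_{0,n}(t)\|\le\|\tau_yh_n^0-h_n^0\|+K\int\|\eta_n(v)\|_{L^1(\Omega)}\,d\lambda_{0,n}(v)+\frac C{\log K}.
\]
The region $|v|>R$ contributes at most $C/R$ to the integral, since $\|\eta_n(v)\|_{L^1(\Omega)}\le C\jb v$.

Now let $|v|\le R$. The first term of $\eta_n$ is at most $C_R\big((1-a_n)\mm_n+(1-\tilde a_n)\tilde\mm_n\big)$, which tends to zero in $L^1(\Omega)$ by \eqref{eq:an}. For the second term we use \eqref{eq:nur}. The set $\{\nu[r](v):|v|\le R\}$ is compact in $L^1(\Omega)$, so translations are uniformly continuous on it. Letting $n\to\infty$, $y\to0$, $R\to\infty$ and $K\to\infty$ in this order gives
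\[
\lim_{y\to0}\limsup_{n\to\infty}\,\sup_{t\le T}\|\tau_yh_{0,n}(t)-h_{0,n}(t)\|=0 .
\]
Thus $\int\varphi\,dh_{0,n}$ is asymptotically close in $L^1(\Omega)$ to its mollifications in $x$, and these converge by Step 2. So \eqref{eq:strong} holds for $h_{0,n}$ too, and \eqref{eq:nur} holds with $f_n,f$ in place of $r_n,r$.

Apply \eqref{eq:strong} to $\jb v$ and to a countable dense subset of $C_c(\R^3)$. After a further extraction, for almost every $(t,x)$,
\begin{equation}\label{eq:ae}
\jb v\,u_n(t,x,dv)\to\jb v\,u(t,x,dv)\ \text{ weakly},\qquad a_n(t,x)\to1 .
\end{equation}
At such a point, every gain or loss term formed from two components converges weakly in $v$. Indeed, $b_n\to\pi|z|$ locally uniformly, and $b_n\le\CC\jb v\jb{v_*}$.

\step{Step 5: The equations for $h_0$ and $h_1$.}
The measures $\nu_nh_{i,n}$ and $\Q_{B_n}^+(h_{0,n},h_{0,n})$ have mass in $v$ at most $\int\nu_n\,dh_n$. By \eqref{eq:UI}, \eqref{eq:ae} and Vitali's theorem, the first two equations of \eqref{eq:split} pass to the limit in the sense of distributions, together with their initial conditions. The limiting collision terms have finite mass, by \eqref{eq:h1} and Fatou's lemma.

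Test with products of a function of $(t,x)$, taken from a countable dense family, and a function of $v$. We see that for $\lambda_i$-almost every $v$, the function $p_i(\cdot,\cdot,v)$ solves its transport equation with all terms in $L^1(\Omega)$. Hence the two equations hold along characteristics.

\step{Step 6: The equation for $g$.}
Let $S_n:=\Q_{B_n}^+(r_n,f_n+h_{0,n})$ and $S:=\Q^+(r,f+h_0)$. These are functions, by Lemma \ref{lem:ref}. Fix $t\le T$ and $\varphi\in C_c(X\times\R^3)$ with $0\le\varphi\le1$. For $0\le s\le t$, put
\[
\psi_n(s,x,v):=\varphi\big(x+(t-s)v,v\big)\exp\Big(-\int_s^t\nu_n\big(s',x+(s'-s)v,v\big)\,ds'\Big).
\]
Define $\psi$ in the same way, with $\nu=\nu[f]$. These functions vanish outside a fixed bounded set $\Omega_0\times\{|v|<R\}$, where $\Omega_0\subset[0,t]\times X$. By Step 4, $\psi_n\to\psi$ in $L^1$. Duhamel's formula and (i) give
\begin{equation}\label{eq:duh}
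\int\varphi\,g_n(t)\,dxdv=\int\psi_nS_n\,dv\,dx\,ds+o(1).
\end{equation}
Let $E_j:=\{(s,x)\in\Omega_0:\sup_n\mm_n\le j\}$. By \eqref{eq:ae}, $|\Omega_0\setminus E_j|\to0$ as $j\to\infty$.

\textit{Contribution of $E_j$.} With $\bar r_n=\bar h_{1,n}+\bar g_n$, we have
\[
S_n\le2\Q^+(\bar r_n,f_n)+2\Q^+(r_n-\bar r_n,f_n).
\]
Since $[\bar r_n]\le C_K$, Lemma \ref{lem:carleman} shows that the first term is bounded in $L^2(E_j\times\{|v|<R\})$. By \eqref{eq:trunc}, the second has $L^1$ norm at most $Cj\eps(K)$ on this set. So $S_n$ is uniformly integrable there. By \eqref{eq:ae} and dominated convergence, its weak $L^1$ limit is $S$. As $0\le\psi_n\le1$ and $\psi_n\to\psi$ in measure, we conclude that $\int_{E_j}\int\psi_nS_n\to\int_{E_j}\int\psi S$.

\textit{Contribution of $\Omega_0\setminus E_j$.} We show that it tends to zero as $j\to\infty$, uniformly in $n$. The non-negative function $S_n-\Q_{B_n}^+(g_n,g_n)$ has mass in $v$ at most $2\int\nu_n\,dh_n$, so \eqref{eq:UI} applies to it. For the rest we use the classical inequality of \cite{DL89}, obtained by splitting according to whether $g'g_*'\le Mgg_*$. For $M>1$,
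\[
\Q_{B_n}^+(g_n,g_n)\le M\nu_ng_n+\frac{e_n}{\log M},\qquad e_n\ge0,\qquad\int e_n\,dv=4D_{B_n}(g_n).
\]
By Duhamel's formula, the characteristics on which $g_n^\sharp(t)>K$ contribute at most $\int_{g_n(t)>K}g_n(t)\le C/\log K$. On the other characteristics, the same formula gives $\psi_ng_n\le K$ at all times $s\le t$. Therefore
\[
\int_{\Omega_0\setminus E_j}\int\psi_n\,\Q_{B_n}^+(g_n,g_n)\le\frac C{\log K}+\frac C{\log M}+C_RMK\int_{\Omega_0\setminus E_j}\mm_n ,
\]
and the claim follows from the uniform integrability of $\mm_n$.

Letting $n\to\infty$ and then $j\to\infty$ in \eqref{eq:duh}, we get $\int\varphi\,g(t)=\int\psi S$. Thus, for each $t$ and almost every $(x,v)$,
\[
g^\sharp(t)=\int_0^t\exp\Big(-\int_s^t\nu^\sharp\,ds'\Big)S^\sharp(s)\,ds .
\]
Since $g^\sharp(T)$ and $\int_0^T\nu^\sharp ds$ are finite almost everywhere, so is $\int_0^TS^\sharp ds$. The right side is therefore a version of $g$ which solves the third equation of \eqref{eq:split} along characteristics.

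\step{Step 7: The entropy bound.}
The functional $\int g\log^+g$ is convex and weakly lower semicontinuous. For the dissipation we argue by convexity, as in \cite{DL91}. The quantity $2D_{B_n}(g_n)$ is the relative entropy of the measure $B_ng_n(v)g_n(v_*)\,d\sigma\,dv\,dv_*$ with respect to its image under the collision involution. This involution is continuous away from $\{v=v_*\}$, so both measures converge weakly wherever \eqref{eq:ae} holds. Joint lower semicontinuity of the relative entropy gives $D(g)\le\liminf D_{B_n}(g_n)$ almost everywhere. Fatou's lemma now yields \eqref{eq:ent}.
\end{proof}

\subsection{Proof of Global Existence and Weak Stability}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $h_n^0$ be the convolution of $f^0$ with a product of compactly supported mollifiers in $x$ and in $v$, at scale $1/n$. This is a bounded function. The same convolution sends $dx\,d\lambda_0$ to $dx\,d\lambda_{0,n}$, so Jensen's inequality gives $\HH(h_n^0)\le\HH(f^0)$. Moreover,
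\[
\|\tau_yh_n^0-h_n^0\|\le\|\tau_yf^0-f^0\|=\int\|p(\cdot+y,v)-p(\cdot,v)\|_{L^1(X)}\,d\lambda_0(v),
\]
which tends to zero with $y$ by dominated convergence.

Let $f_n$ be the split solution given by Lemma \ref{lem:approx}. Its initial moments of order at most two converge to those of $f^0$. For large $n$, Propositions \ref{prop:ent} and \ref{prop:compact} apply with $N+1$ in place of $N$. The limit $f$ satisfies (a) and (c) of Definition \ref{def:adm}, with $\Lambda$ depending only on $N$. It is a mild solution with reference measure $\lambda_0+\lambda_1+dv$. Mass and momentum pass to the limit by the bound on $\int Wdf_n$, and the second moments are lower semicontinuous. This gives (b).

To prove \eqref{eq:prop}, take $\lambda=\lambda_0+\lambda_1+e^{-|v|^2}dv$. The density $F$ of $f(t)$ with respect to $dx\,d\lambda$ is a convex combination of $p_0$, $p_1$ and $e^{|v|^2}g$, whose weights are the densities of the three summands of $\lambda$. By convexity,
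\[
\int F\log^+F\,dx\,d\lambda\le\sum_{i=0,1}\int p_i\log^+p_i\,dx\,d\lambda_i+\int g\big(\log^+g+|v|^2\big)dxdv .
\]
Now use \eqref{eq:anylambda}, \eqref{eq:h2} and \eqref{eq:ent}.

If $f^0$ is a function, then $\lambda_0\ll dv$, and $\lambda_1\ll dv$ by Lemma \ref{lem:ref}. Hence $f$ is a mild solution with reference measure $dv$, and so a renormalized solution. It is continuous in $L^1$ because $f^\sharp$ is.
\end{proof}

\begin{proof}[Proof of weak stability in Theorem \ref{th:stab}]
Apply Proposition \ref{prop:compact} with all orders equal to $\infty$ and $g_n^0=0$. The terms that make up $\int W(0)\,df_n^0$ are lower semicontinuous and their sum converges, so each of them converges. Property (b) then passes to the limit as above.
\end{proof}

\subsection{Proof of Weak-Strong Uniqueness}

\begin{proof}
We adapt the $L^1$ argument of Lions \cite{Lions}. Express both solutions with a common reference measure. Put $k:=(\bar f-f)_+$ and $M(t):=\operatorname{ess\,sup}_x\int\jb v^3\bar f(t,x,dv)$. The collision terms of $\bar f$ are integrable against $\jb v^2$, so $\bar f$ conserves mass and energy. By (b),
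\begin{equation}\label{eq:ws}
\int\jb v^2\,d|f-\bar f|(t)=2\int\jb v^2\,dk(t)+\int\jb v^2\,d(f-\bar f)(t)\le2\int\jb v^2\,dk(t).
\end{equation}
Since $f\ge\bar f-k\ge0$, we have $\Q^+(\bar f,\bar f)-\Q^+(f,f)\le2\Q^+(k,\bar f)$. On the set where $\bar f>f$,
\[
\nu[f]f-\nu[\bar f]\bar f=-\nu[\bar f]k+\big(\nu[f]-\nu[\bar f]\big)f\le-\nu[\bar f]k+\nu[(f-\bar f)_+]\bar f .
\]
Hence, along characteristics,
\[
\Tr k\le2\Q^+(k,\bar f)-\nu[\bar f]k+\nu[(f-\bar f)_+]\bar f .
\]
Every term on the right is integrable against $\jb v^2$. Using $2\int\jb{v'}^2d\sigma=\jb v^2+\jb{v_*}^2$, we obtain
\[
\begin{split}
\int\jb v^2\,dk(t)&\le\int_0^t\!\!\int\pi|z|\jb{v_*}^2\,|f-\bar f|(s,x,dv)\,\bar f(s,x,dv_*)\,dx\,ds\\
&\le\CC\int_0^tM(s)\int\jb v\,d|f-\bar f|(s)\,ds .
\end{split}
\]
By \eqref{eq:ws} and Gronwall's lemma, $f=\bar f$ on $[0,T]$.
\end{proof}

\appendix
\section{Geometry of Collision Spheres}

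The first two lemmas are versions for measures of the plane estimate and the Carleman representation used in \cite{Qi}. The third rests on a formula of Blaschke--Petkantschin type, in the spirit of Drury's estimates for $k$-plane transforms \cite{Drury}.

\begin{lemma}\label{lem:plane}
\textbf{\textup{[Plane estimate]}} Let $v\ne v_*$, and let $d(\cdot)$ be the distance to a plane. Then, for $w>0$,
\[
\int\one_{d(v')<w}\,d\sigma\le\frac{2w}{|z|},\qquad\int\log^+\frac1{d(v')}\,d\sigma\le2+\log^+\frac1{|z|}.
\]
Moreover, $[\Q^+(m,m_*)]\le\pi\|m\|\,\|m_*\|$.
\end{lemma}

\begin{proof}
By Archimedes' theorem, for each unit vector $e$ the variable $e\cdot v'$ is uniformly distributed on an interval of length $|z|$. This gives the first and the last assertion. The logarithmic integral is at most $\frac2{|z|}\int_0^{|z|/2}\log^+(1/c)\,dc\le1+\log^+(2/|z|)$.
\end{proof}

A point $v_*+y$ belongs to $\mathtt S_{v,v_*}$ if and only if $|y|^2-y\cdot z=0$. On the sphere, whose area is $\pi|z|^2$, the $y$-gradient of this expression has length $|z|$. The coarea formula therefore gives
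\begin{equation}\label{eq:delta}
\pi|z|\int\varphi(v')\,d\sigma=\int\varphi(v_*+y)\,\delta\big(|y|^2-y\cdot z\big)\,dy .
\end{equation}

\begin{lemma}\label{lem:carleman}
\textbf{\textup{[Carleman estimate]}} If $[r]<\infty$, then $\Q^+(r,m)$ is a function, and
\[
\Q^+(r,m)(v)\le[r]\int|v-v_*|^{-1}\,dm(v_*).
\]
\end{lemma}

\begin{proof}
By superposition and translation we may take $m=\delta_0$. Restricting $r$ to a ball and mollifying it do not increase $[r]$. By approximation, we may therefore assume that $r$ is a continuous function with compact support. Its integral over every plane is then at most $[r]$. For $0\le\varphi\in C_c(\R^3)$, \eqref{eq:delta} gives
\[
\int\varphi\,d\Q^+(r,\delta_0)=\int\varphi(y)\Big(\int r(z)\,\delta\big(|y|^2-y\cdot z\big)\,dz\Big)dy\le[r]\int\frac{\varphi(y)}{|y|}\,dy .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:geo}
\textbf{\textup{[Geometric mean]}} For $0\le\phi\in L^1(\R^3)$ and every $v_*\in\R^3$,
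\[
\int|v-v_*|^6\exp\Big(3\int\log\phi(v')\,d\sigma\Big)dv\le\CC\,\|\phi\|_{L^1}^3 .
\]
\end{lemma}

\begin{proof}
Take $v_*=0$. Let $y_i=\frac12(z+|z|\sigma_i)$ for $i=1,2,3$, and let $\Delta=|\det(y_1,y_2,y_3)|$. For linearly independent $y_1,y_2,y_3$, the three equations $y_i\cdot z=|y_i|^2$ form a linear system in $z$ with determinant $\pm\Delta$. Hence $\int\prod_i\delta(|y_i|^2-y_i\cdot z)\,dz=1/\Delta$, and \eqref{eq:delta} yields
\begin{equation}\label{eq:BP}
\int\pi^3|z|^3\Big(\int\phi(y_1)\phi(y_2)\phi(y_3)\,\Delta\,d\sigma_1d\sigma_2d\sigma_3\Big)dz=\|\phi\|_{L^1}^3 .
\end{equation}
Write $\Delta=|y_1|\cdot\operatorname{dist}(y_2,\R y_1)\cdot\operatorname{dist}(y_3,\R y_1+\R y_2)$. The $i$-th factor is at least the distance from $y_i$ to a plane which does not depend on $\sigma_i$. By scaling and Lemma \ref{lem:plane},
\[
\int\log\Delta\,d\sigma_1d\sigma_2d\sigma_3\ge3\log|z|-6 .
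\]
By Jensen's inequality, the inner integral in \eqref{eq:BP} is thus at least $e^{-6}|z|^3\exp\big(3\int\log\phi(v')\,d\sigma\big)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abr} F.~Abrahamsson. Strong $L^1$ convergence to equilibrium without entropy conditions for the Boltzmann equation. \emph{Comm. Partial Differential Equations} 24 (1999), 1501--1535.
\bibitem{CFG} C.~Cercignani, A.~Frezzotti, and P.~Grosfils. The structure of an infinitely strong shock wave. \emph{Phys. Fluids} 11 (1999), 2757--2764.
\bibitem{DHM} Y.~Deng, Z.~Hani, and X.~Ma. Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818.
\bibitem{DL89} R.~J. DiPerna and P.-L. Lions. On the Cauchy problem for Boltzmann equations: global existence and weak stability. \emph{Ann. of Math.} 130 (1989), 321--366.
\bibitem{DL91} R.~J. DiPerna and P.-L. Lions. Global solutions of Boltzmann's equation and the entropy inequality. \emph{Arch. Rational Mech. Anal.} 114 (1991), 47--55.
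\bibitem{Drury} S.~W. Drury. Generalizations of Riesz potentials and $L^p$ estimates for certain $k$-plane transforms. \emph{Illinois J. Math.} 28 (1984), 495--512.
\bibitem{GLPS} F.~Golse, P.-L. Lions, B.~Perthame, and R.~Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76 (1988), 110--125.
\bibitem{Grad} H.~Grad. Singular and nonuniform limits of solutions of the Boltzmann equation. In \emph{Transport Theory}, SIAM-AMS Proc. I (1969), 269--308.
\bibitem{GMM} M.~P. Gualdani, S.~Mischler, and C.~Mouhot. Factorization of non-symmetric operators and exponential $H$-theorem. \emph{M\'em. Soc. Math. Fr.} 153 (2017).
\bibitem{Lions} P.-L. Lions. Compactness in Boltzmann's equation via Fourier integral operators and applications I, II. \emph{J. Math. Kyoto Univ.} 34 (1994), 391--427 and 429--461.
\bibitem{LM} X.~Lu and C.~Mouhot. On measure solutions of the Boltzmann equation, part I: moment production and stability estimates. \emph{J. Differential Equations} 252 (2012), 3305--3363.
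\bibitem{MW} S.~Mischler and B.~Wennberg. On the spatially homogeneous Boltzmann equation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 16 (1999), 467--501.
\bibitem{OAI} OpenAI. Nonuniqueness for the periodic hard-sphere Boltzmann equation; Nonuniqueness with local conservation for the hard-sphere Boltzmann equation. Preprints, github.com/openai/math, 2026.
\bibitem{Qi} C.~Qi. Boltzmann equation and hard sphere gas with singular initial data: well-posedness, kinetic limit, and weak stability. arXiv:2610.31570.
\bibitem{Serre} D.~Serre. Divergence-free positive symmetric tensors and fluid dynamics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1209--1234.
\bibitem{Zhu} Y.~Zhu. Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one. arXiv:2612.02164.
\end{thebibliography}
\end{document}
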